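\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\IL}{\mathbb L}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\Po}{\mathtt P_\omega}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\bar a}
\newcommand{\life}{\mathfrak t}
\newcommand{\Hel}{\mathsf H}
\newcommand{\KL}{\mathsf D}
\DeclareMathOperator{\hm}{hm}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{df}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Makarov's theorem for random walks among ergodic conductances on $\Z^2$}
\author{Claude}
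\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the hitting distribution of a deterministic set of diameter $R$ for the random walk on $\Z^2$ among stationary, ergodic and uniformly elliptic conductances. For connected sets we prove that it is carried, up to a vanishing mass, by $R^{1+o(1)}$ points of mass $R^{-1+o(1)}$. This holds in probability, uniformly in the set, and without any mixing assumption. The upper bound on the number of points extends to uniformly perfect sets. We also prove that the law of the environment seen from the hitting point is absolutely continuous with respect to the static law, uniformly in the set.
\\[.3cm]\textbf{Keywords:} random conductance model, harmonic measure, Makarov's theorem, corrector, relative entropy
\\[.3cm]\textbf{AMS subject classifications:} 60K37, 31A15, 35B27
\end{abstract}

\section{Introduction and results}

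This paper is about the place where a planar random walk among random conductances first meets a large set. For Brownian motion, Makarov~\cite{Mak} proved that the hitting distribution of a continuum has dimension one, however rough the continuum is. Jones and Wolff~\cite{JW} proved that the dimension is at most one for every compact set. Lawler~\cite{Law} transferred Makarov's theorem to the simple random walk, and his result has been applied to growth models in~\cite{LS}. It is natural to ask which other planar processes have this property; several questions of this kind are raised in~\cite{BS}. For random conductances, the harmonic measure from infinity was constructed by Boivin and Rau~\cite{BR}. As far as we know, its dimension has not been determined, even for i.i.d.\ conductances.

The continuous theory shows that ellipticity alone does not decide the question. For uniformly elliptic operators in divergence form, the dimension can be arbitrarily close to two~\cite{Sw}, and it can exceed one for scalar coefficients~\cite{Per}. Guill\'en-Mola~\cite{GM} proved that it equals one in finitely connected domains if the coefficients are continuous up to the boundary, or are symmetric, of determinant one and in VMO. For measurable coefficients his bounds depend on the ellipticity ratio. Harmonic measure in periodic homogenization is studied in~\cite{DGMQ,SZ}.

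In an ergodic environment one has the quenched invariance principle (see the survey~\cite{Bis}), and the walk looks Brownian at all large scales around most points. But there is no rate of convergence, and the harmonic measure may live on only $R$ of the $R^2$ points of a box. One therefore has to exclude that the walk is drawn, scale after scale, towards the exceptional points. We show that stationarity alone excludes this.

Let us give the precise setting. The environment $\omega=(\omega_{x,y})$ assigns a positive conductance to each nearest-neighbor edge of $\Z^2$. Its law $\IP$ is stationary and ergodic under the shifts $(\theta_x,x\in\Z^2)$, and we assume the following.

\medskip\noindent
\textbf{Condition UE.} For some $\kappa\in(0,1]$, all conductances lie in $[\kappa,\kappa^{-1}]$.
\medskip

Under $\Po^x$, the walk $X$ starts at $x$ and has generator
\[
\LL h(y)=\sum_{z\sim y}\omega_{y,z}\big(h(z)-h(y)\big).
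\]
Its jump chain is the usual discrete-time walk, so the two have the same hitting distributions. For a finite set $K$ with hitting time $\tau_K$, the limit
\[
\hm_K(y)=\lim_{|x|\to\infty}\Po^x[X(\tau_K)=y],\qquad y\in K,
\]
exists for every such $\omega$, by~\cite{BR}. We write $R=R_K$ for the Euclidean diameter of $K$.

\begin{df}
Let $\Lambda\ge2$. A finite set $K\subset\Z^2$ is \emph{$\Lambda$-perfect} if for all $x\in K$ and $r\in[1,R]$ there is $y\in K$ with $r/\Lambda\le|x-y|\le r$.
\end{df}

Connected sets are $2$-perfect. Discretized self-similar Cantor sets give disconnected examples. Our main result is the following.

\begin{theo}\label{T1}
Assume Condition UE, and let $\eps>0$ and $\Lambda\ge2$. As $R\to\infty$,
\begin{itemize}
\item[(i)] $\IE\big[\hm_K\{y:\hm_K(y)<R^{-1-\eps}\}\big]\to0$, uniformly over $\Lambda$-perfect sets $K$;
\item[(ii)] $\IE\big[\hm_K\{y:\hm_K(y)>R^{-1+\eps}\}\big]\to0$, uniformly over connected sets $K$.
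\end{itemize}
In particular, uniformly over connected sets,
\begin{equation}\label{entropy}
-\frac1{\log R}\sum_{y\in K}\hm_K(y)\log\hm_K(y)\longrightarrow1\qquad\text{in }L^1(\IP).
\end{equation}
\end{theo}

The estimates behind Theorem~\ref{T1} also show that the walk does not hit $K$ at exceptional points, whatever the notion of exceptional is.

\begin{theo}\label{T2}
Assume Condition UE. For all $\eps>0$ and $\Lambda\ge2$ there is $\delta>0$ such that, for every event $\mathcal B$ with $\IP[\mathcal B]\le\delta$ and every $\Lambda$-perfect set $K$,
\[
\IE\big[\hm_K\{y:\theta_y\omega\in\mathcal B\}\big]\le\eps .
\]
\end{theo}

In both theorems $K$ is chosen independently of the environment. We make no claim about sets that depend on $\omega$, or about sets that are not uniformly perfect. We obtain no rate, so for constant conductances and connected sets the result of~\cite{Law} is more precise.

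The proof compares the walk with a diffusion whose coefficient at distance $r$ from $K$ is the local effective conductivity at scale $r$. This coefficient may converge arbitrarily slowly. However, its oscillations and the errors of the comparison are square summable over dyadic scales, by a stationary form of Dorronsoro's estimate~\cite{Dor}. That a square-sum condition should control harmonic measure is the idea of Fefferman, Kenig and Pipher~\cite{FKP}. Here $K$ carries no surface measure, and we apply this idea on the space of environments instead: we bound the entropy of the environment seen from the endpoint of the diffusion by measuring how the endpoint reacts to a shift of the environment.

Section~\ref{S2} contains deterministic estimates. In Section~\ref{S3} we construct the diffusion, compare it with the walk, and prove Theorem~\ref{T2}. Theorem~\ref{T1} is proved in Section~\ref{S4}.

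The constants $c,C$, and those implied by $\lesssim$ and $\asymp$, depend only on $\kappa$ and $\Lambda$. Any further dependence is shown by a subscript. We write $B(x,r)$ for a Euclidean ball and $E^{[r]}$ for the closed $r$-neighborhood of a set $E$.

\section{Auxiliary results}\label{S2}

Fix a $\Lambda$-perfect set $K$. By stationarity we may assume that $0\in K$. We translate the network by an independent vector $U$, uniform in $[0,1)^2$, and still call it $\omega$. Its law is then invariant and ergodic under all shifts $\theta_x$, $x\in\R^2$. The walk lives on $\IL=U+\Z^2$, and $\hm_K$ is regarded as a measure on $K'=K+U$.

Let $\ba$ be the homogenized matrix, defined in Section~\ref{S31}. For now we only use that it is symmetric, with eigenvalues in $[\kappa,\kappa^{-1}]$. For a matrix field $A$, put $L_A=\dv(A^{T}\nabla\,\cdot\,)$.

We use the following standard consequences of Condition UE and Delmotte's theorem~\cite{Del}.
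\begin{itemize}
\item Positive $\LL$-harmonic functions satisfy the Harnack inequality.
\item There is $a_0>0$ such that, if $h$ is $\LL$-harmonic in $B(x,2r)$ with mean square at most $1$ there, then $|h(y)-h(z)|\lesssim(|y-z|/r)^{a_0}$ in $B(x,r)$.
\item The walk moves less than $r$ in time $cr^2$ with probability at least $1/2$.
\item The Green function of the walk killed on leaving $B(x,6r)$ satisfies, for $y,z\in B(x,3r)$,
\begin{equation}\label{green}
1\lesssim G(y,z)\lesssim\log\Big(2+\frac r{1+|y-z|}\Big).
\end{equation}
\end{itemize}
We also use the entropy inequality. If $\KL(P\|Q)$ is the relative entropy of two probability measures, then
\begin{equation}\label{entineq}
P(E)\log\frac1{Q(E)}\le\KL(P\|Q)+\log2 .
\end{equation}

Let $\widehat K$ be the union of the closed unit squares centered at the points of $K$.

\begin{lm}\label{Lhit}
Let $1\le r\le20R$. Started at a point $x$ within distance $r$ of $K'$, the walk hits $K'$ before leaving $B(x,6r)$ with probability at least $c$. The same holds for $\widehat K$ and the Brownian motion with generator $L_{\ba}$. The logarithmic capacity of $\widehat K$ is of order $R$.
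\end{lm}

\begin{proof}
Start from a point of $K'$ within distance $r$ of $x$, and let $s_n=(r\wedge R)(10\Lambda)^{-n}$. For $n=0,1,\dots$, as long as $s_n\ge1$, add for each point already chosen a point of $K'$ at distance between $s_n/\Lambda$ and $s_n$ from it. The uniform measure $\mu$ on the resulting set is supported in $B(x,3r)$. It satisfies $\mu(B(y,t))\lesssim(t/r)^a$ for $t\ge1$, where $a=\log2/\log(10\Lambda)$. By~\eqref{green}, $\sum_zG(y,z)\mu(z)\asymp1$ for $y\in B(x,3r)$. Thus the $\mu$-average of the local times of the killed walk has first moment at least $c$ and second moment at most $C$, so it is positive with probability at least $c$. The same construction in $K$, with $\mu$ spread over unit squares, proves the last two claims.
\end{proof}

We now replace $K$ by a soft obstacle. Let $r_0=2^{j_0}$ be larger than a suitable constant, and assume $R\ge100r_0$. Let $d(x)$ be the distance from $x$ to $K\cup\{|y|\ge8R\}$, and let $N=K^{[2r_0]}$. Choose smooth deterministic functions on $\R^2$ as follows:
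\begin{itemize}
\item $\ell$ is a regularized distance, with $r_0+d\le\ell\lesssim r_0+d$ and $|\nabla^k\ell|\lesssim_k\ell^{1-k}$;
\item $0\le V\le r_0^{-2}$, with $V=r_0^{-2}$ on $\{d\le r_0\}$, $V=0$ on $\{d\ge2r_0\}$, and $|\nabla V|\lesssim r_0^{-3}$;
\item $f$ is a probability density supported in $\{3R\le|x|\le4R\}$, with $f+R|\nabla f|\lesssim R^{-2}$.
\end{itemize}
Let $m_0$ be the least integer such that $\ell\le2^{m_0}$ on the support of $V$. Then $2^{m_0}\asymp r_0$.

For $x\in\IL$, let $\hat F(x)$ be the integral of a function $F$ over the unit square centered at $x$, which we call the cell of $x$. Start the walk from the law $\hat f$, kill it at rate $V$, and let $\pi^{\rm rw}$ be the law of the point where it is killed.

\begin{lm}\label{Lsoft}
If $B\subset K'$ and $1\le M\le R/r_0$, then
\[
\hm_K(B)\lesssim\pi^{\rm rw}\big(N\cap B^{[Mr_0]}\big)+M^{-c}.
\]
\end{lm}

\begin{proof}
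Let $\mathcal A$ be the event that the walk first hits $K'$ in $B$ and does so before leaving $B(0,7R)$. Let $S$ be the set of lattice points with $3R-1\le|x|\le4R+1$. From any $x\in S$ the walk reaches $B(0,R/2)$, and then $K'$, before leaving $B(0,7R)$ with probability at least $c$, by Lemma~\ref{Lhit}. If it leaves that ball, it must return to $S$ before hitting $K'$. Hence
\[
\hm_K(B)\le\max_{x\in S}\Po^x[X(\tau_{K'})\in B]\lesssim\max_{x\in S}\Po^x[\mathcal A]\lesssim\Po^{\hat f}[\mathcal A],
\]
where the last step is the Harnack inequality.

On $\mathcal A$ the walk enters $N$ alive, at a point $z$. Think of the killing as a mark on a path that continues forever. From a point of $K'$, the mark occurs within distance $r_0/2$ with probability at least $c$. Apply Lemma~\ref{Lhit} along a geometric sequence of radii. Except with probability $CM^{-c}$, the walk from $z$ both hits $K'$ and is marked before leaving $B(z,Mr_0/2)$. In that case the mark lies in $N$, within distance $Mr_0$ of the hitting point.
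\end{proof}

Next we introduce a class of diffusions. Below, $C_0$ is a fixed constant, large enough for the coefficients of Section~\ref{S3}. The parameter $\eta$ lies in $(0,\eta_0]$, with $\eta_0=\eta_0(\kappa,\Lambda)$ small.

\begin{df}
A smooth matrix field $A$, not necessarily symmetric, and a smooth function $W\ge0$ form an \emph{admissible pair} if
\[
|A-\ba|+\ell|\nabla A|+\ell^2|\nabla^2A|\le C_0\eta,\qquad\ell^2W+\ell^3|\nabla W|\le C_0 .
\]
\end{df}

Given such a pair, let $\Xi$ be the diffusion with generator $L_A$, started from $f$ and killed at rate $V+W$. Let $\life$ be its lifetime. Its occupation density $u$ solves
\begin{equation}\label{equ}
-\dv(A\nabla u)+(V+W)u=f,
\end{equation}
and $\pi=(V+W)u$ is the probability density of the point where it is killed.

We have $u\gtrsim1$ on $\{2R\le|x|\le5R\}$, by comparison with the Green function of a slightly larger annulus. So $\ell^2f+\ell^3|\nabla f|\lesssim u$. The Harnack inequality and the interior Schauder estimates~\cite{GT}, on balls $B(x,c\ell(x))$, give
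\begin{equation}\label{harn}
\ell|\nabla u|+\ell^2|\nabla^2u|\lesssim u .
\end{equation}
Since $V=r_0^{-2}$ outside $B(0,8R)$, comparison with an exponential gives $u(x)\le C_Re^{-|x|/C_R}$, uniformly over admissible pairs. Together with~\eqref{harn}, this justifies all integrations and summations by parts below.

The next lemma constructs a strong barrier in the sense of Ancona~\cite{An}.

\begin{lm}\label{Lbar}
There are $\alpha\in(0,1)$, $c_1>0$ and a smooth function $\psi\asymp\ell^\alpha$, with $\ell|\nabla\psi|\lesssim\psi$, such that for every admissible $A$,
\[
-L_A\psi+V\psi\ge c_1\psi\,\ell^{-2}.
\]
\end{lm}

\begin{proof}
Consider first the pair $(\ba,0)$, and let $r\ge\ell(x)$. Started at $x$, the process is killed before time $Cr^2$ and before leaving $B(x,Cr)$ with probability at least $c$. Indeed, it reaches $\widehat K$ (Lemma~\ref{Lhit}) or $\{|y|\ge8R\}$ with such a probability, and is then killed within distance $r_0$ with probability at least $c$. Iterating, we find $\alpha\in(0,1)$ such that
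\begin{equation}\label{escape}
P^x\big[\Xi\text{ leaves }B(x,M\ell(x))\text{ alive}\big]\lesssim M^{-2\alpha},\qquad M\ge1 .
\end{equation}
It also follows that the expected time spent in $\{\ell\le r\}$ is at most $Cr^2$, from any starting point. Hence the expected time spent in $\{r/2<\ell\le r\}$ is at most $Cr^2\min\{1,(\ell(x)/r)^{2\alpha}\}$.

Summing over dyadic $r$ shows that $\psi(x)=E^x\int_0^\life\ell^{\alpha-2}(\Xi_t)\,dt$ is at most $C\ell(x)^\alpha$. The time spent in $B(x,c\ell(x))$ gives the matching lower bound. Since $-L_{\ba}\psi+V\psi=\ell^{\alpha-2}$, the Schauder estimates yield $\ell|\nabla\psi|+\ell^2|\nabla^2\psi|\lesssim\psi$. Thus $|(L_A-L_{\ba})\psi|\lesssim\eta\psi\ell^{-2}$, and it suffices to take $\eta_0$ small.
\end{proof}

Put $w_r=(\ell/r)^\alpha\ell^{-2}$. We call a positive probability density $\Gamma$ \emph{$r$-regular} if $r|\nabla\Gamma|+r^2|\nabla^2\Gamma|\lesssim\Gamma$.

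\begin{lm}\label{Locc}
For every admissible pair, $r\ge r_0$ and $y\in\R^2$:
\begin{itemize}
\item[(i)] $\int u\,\ell^{-2}\lesssim\log R$, and $P[\int_0^\life\ell^{-2}(\Xi_t)\,dt>t_0]\lesssim R^\alpha e^{-c_1t_0}$ for all $t_0>0$;
\item[(ii)] $\int_{B(y,r)\cap\{\ell\le r\}}u\,w_r\lesssim\pi(B(y,Cr))$;
\item[(iii)] $\int_{\{\ell\le2r\}}\Gamma(y-x)u(x)w_r(x)\,dx\lesssim\Gamma*\pi(y)$ for every $r$-regular $\Gamma$.
\end{itemize}
\end{lm}

\begin{proof}
By Lemma~\ref{Lbar} and It\^o's formula,
\begin{equation}\label{super}
E^x\int_0^\life\ell^{\alpha-2}(\Xi_t)\,dt\lesssim\ell(x)^\alpha,\qquad P^x\Big[\sup_{t<\life}\ell(\Xi_t)\ge r\Big]\lesssim(\ell(x)/r)^\alpha .
\end{equation}
By the strong Markov property, each of the $O(\log R)$ dyadic ranges of $\ell$ contributes $O(1)$ to $\int u\ell^{-2}$. The tail bound in (i) holds because $\psi(\Xi_t)\exp(c_1\int_0^t\ell^{-2})\mathbf 1\{t<\life\}$ is a supermartingale.

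By~\eqref{super}, the left side of (ii) is at most $C$ times the probability of visiting $B(y,r)\cap\{\ell\le r\}$. It remains to see that, from a point with $\ell\le r$, the process is killed within distance $Cr$ with probability at least $1/2$. For a large constant $M$, it is killed before $\ell$ reaches $Mr$ with probability at least $3/4$. Until then, \eqref{super} bounds the expected elapsed time by $C_Mr^2$ and the expected value of $\int\ell^{-1}dt$ by $C_Mr$. These bound the martingale part and the drift, respectively, and (ii) follows.

For (iii), cover the plane by balls of radius $2r$ with bounded overlap and apply (ii). The kernel $\Gamma$ varies by a bounded factor over distances of order $r$.
\end{proof}

Our last auxiliary result bounds the effect of a change of coefficients on the smoothed law of the endpoint. The weight $w_r$ makes changes at scales much smaller than $r$ cheap. Write $\Hel^2(\mu,\nu)=\int(\sqrt\mu-\sqrt\nu)^2$.

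\begin{lm}\label{Lstab}
Let $(A,W)$ and $(A',W')$ be admissible, with densities $u,\pi$ and $u',\pi'$. Put
\[
\Delta^2=|A-A'|^2+\ell^2(\sqrt W-\sqrt{W'})^2 .
\]
If $r\ge2^{m_0}$ and $\Gamma$ is $r$-regular, then
\[
\Hel^2(\Gamma*\pi,\Gamma*\pi')\lesssim\int u\,\Delta^2w_r .
\]
\end{lm}

\begin{proof}
Let $p=\sqrt u$, $p'=\sqrt{u'}$ and $\Theta=(p-p')^2$. We first prove that
\begin{equation}\label{Theta}
\int\Theta\,w_r\lesssim\int u\,\Delta^2w_r .
\end{equation}
Put $t=p'/p$, $\xi=\nabla\log p$ and $\xi'=\nabla\log p'$. Test the equation for $u$ with $\psi(1-t)$ and the equation for $u'$ with $\psi(1-1/t)$, and add. The right side is $\int f\psi(2-t-1/t)\le0$. Since $\nabla\Theta=(1-t)\nabla u+(1-1/t)\nabla u'$, the left side equals
\begin{align*}
&\int\Theta\big(-L_{A'}\psi+(V+W')\psi\big)+\int(1-t)(A-A')\nabla u\cdot\nabla\psi\\
&\qquad+2\int\psi\,pp'(A'\xi'-A\xi)\cdot(\xi'-\xi)+\int\psi(W-W')p(p-p').
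\end{align*}
By ellipticity and~\eqref{harn},
\[
(A'\xi'-A\xi)\cdot(\xi'-\xi)\ge-C|A-A'|^2\ell^{-2}.
\]
Moreover $pp'\le u+p\sqrt\Theta$, $\ell^2|W-W'|\lesssim\Delta$ and $\Delta\lesssim1$. Lemma~\ref{Lbar} therefore gives
\[
c_1\int\Theta\,\psi\ell^{-2}\lesssim\int\big(u\Delta^2+\Delta p\sqrt\Theta\big)\psi\ell^{-2},
\]
and~\eqref{Theta} follows from Young's inequality.

Now let $\phi$ be a smooth cutoff function of $\ell/r$, equal to $1$ on $\{\ell\le r\}$ and to $0$ on $\{\ell\ge2r\}$. Fix $y$, and write $\Gamma_y=\Gamma(y-\cdot)$. Testing both equations with $\phi\Gamma_y$, and using $(1-\phi)V=0$, we get
\begin{align*}
\Gamma*(\pi-\pi')(y)={}&-\int(A-A')\nabla u\cdot\nabla(\phi\Gamma_y)+\int(u-u')L_{A'}(\phi\Gamma_y)\\
&+\int(1-\phi)\Gamma_y(Wu-W'u').
\end{align*}
On $\{\ell\le2r\}$ we have $1/(\ell r)\lesssim w_r$. So the first two terms are bounded by
\[
C\int_{\{\ell\le2r\}}\Gamma_yw_r\big(\Delta u+\sqrt\Theta\,(p+p')\big).
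\]
On $\{\ell\ge r\}$ we have $(\sqrt{Wu}-\sqrt{W'u'})^2\lesssim(u\Delta^2+\Theta)w_r$. The Cauchy--Schwarz inequality and Lemma~\ref{Locc}(iii) now give
\[
|\Gamma*(\pi-\pi')|^2\lesssim\big(\Gamma*(\pi+\pi')\big)\;\Gamma*\big[(u\Delta^2+\Theta)w_r\big].
\]
Divide by $\Gamma*(\pi+\pi')$, integrate, and use~\eqref{Theta}.
\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{S3}

\subsection{Local effective coefficients}\label{S31}

For functions on $\IL$, let $D_ih(x)=h(x+e_i)-h(x)$ and $D_i^*h(x)=h(x)-h(x-e_i)$. Put $\omega_i(x)=\omega_{x,x+e_i}$ and $\curl h=(D_2^*h,-D_1^*h)$.

We recall the correctors $\varphi^1,\varphi^2$ (see~\cite[Section 3]{Bis}). Their gradients are stationary, square integrable and centered, and $x\mapsto x_k+\varphi^k(x)$ is $\LL$-harmonic. Equivalently, the flux
\[
J_i^k=\omega_i(\delta_{ik}+D_i\varphi^k)
\]
satisfies $\sum_iD_i^*J^k_i=0$. Its mean is $\ba_{ik}$. Since we are in the plane, there are functions $\sigma^k$ with $J^k-\ba e_k=\curl\sigma^k$. Their gradients are also stationary, square integrable and centered.

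Let $\zeta=(\varphi,\sigma)$, interpolated bilinearly on each lattice square. Let $\mathsf m$ be a smooth, radially decreasing probability density supported in the unit disc, and let $\chi$ be the probability density proportional to $\exp(-\sqrt{1+|x|^2})$. Write $\mathsf m_j$ and $\chi_j$ for their rescalings to scale $2^j$. Set $\zeta_j=(\varphi_j,\sigma_j)=\mathsf m_j*\zeta$. With $s=\alpha/4$, define
\[
b_j^2=\sum_{l\ge j}2^{-2s(l-j)}\,4^{-l}\big(1+\chi_l*|\zeta-\zeta_l|^2\big).
\]
The fields $b_j$ and $\nabla\zeta_j$ are stationary.

\begin{lm}\label{Lb}
We have $\sum_{j\ge0}\IE b_j(0)^2<\infty$. Almost surely:
\begin{itemize}
\item[(i)] $\nabla\zeta_j(0)\to0$ as $j\to\infty$;
\item[(ii)] $b_j\ge2^{-j}$, $|\nabla^kb_j^2|\lesssim_k2^{-kj}b_j^2$, and $b_l\le2^{s(l-j)}b_j$ for $l\ge j$;
\item[(iii)] $|\nabla\zeta_j-\nabla\zeta_{j+1}|+2^j|\nabla^2\zeta_j|+4^j|\nabla^3\zeta_j|\lesssim b_j$;
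\item[(iv)] the mean square of $\zeta-\zeta_j$ over $\IL\cap B(x,2^{j+2})$ is at most $C4^jb_j(x)^2$.
\end{itemize}
\end{lm}

\begin{proof}
Let $\mathsf k$ be the radial vector field with $\dv\mathsf k=\delta_0-\mathsf m$. It is integrable and supported in the unit disc. Its Fourier transform $\mathcal F\mathsf k$ satisfies
\[
|\mathcal F\mathsf k(\xi)|=\frac{|1-\mathcal F\mathsf m(\xi)|}{|\xi|}\lesssim\min\{|\xi|,|\xi|^{-1}\}.
\]
We have $2^{-l}(\zeta-\zeta_l)=\mathsf k_l*\nabla\zeta$, where $\mathsf k_l=4^{-l}\mathsf k(2^{-l}\cdot)$. Since $\sum_l|\mathcal F\mathsf k(2^l\xi)|^2\lesssim1$, the spectral theorem gives
\[
\sum_l4^{-l}\,\IE|\zeta(0)-\zeta_l(0)|^2\lesssim\IE|\nabla\zeta(0)|^2 .
\]
This proves the first claim. Item (i) is Wiener's ergodic theorem. Item (ii) follows from the definition and $|\nabla^k\chi|\lesssim_k\chi$. In particular, $b_j$ varies by a bounded factor over distances of order $2^j$.

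For (iii), use the identity
\[
\zeta_j-\zeta_{j+1}=\mathsf m_{j+1}*(\zeta_j-\zeta)-\mathsf m_j*(\zeta_{j+1}-\zeta).
\]
It gives $|\nabla^k(\zeta_j-\zeta_{j+1})|\lesssim_k2^{j(1-k)}b_j$. For $k\ge2$ we have $\nabla^k\zeta_l\to0$ as $l\to\infty$, so we may sum over the scales above $j$, using (ii).

Finally, on each lattice square $\zeta$ is bilinear and $\zeta_j$ is within $C2^{-j}b_j$ of an affine function. Equivalence of norms on bilinear polynomials gives (iv).
\end{proof}

Let $G_j$ be the matrix with columns $e_k+\nabla\varphi_j^k$, and $Q_j$ the matrix with columns $\ba e_k+(\partial_2\sigma_j^k,-\partial_1\sigma_j^k)$. These are the local averages of the gradient and of the flux, so $Q_jG_j^{-1}$ is the local effective conductivity. We use it only where it is close to $\ba$. Let $\vartheta$ be smooth, with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
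\begin{gather*}
\lambda_j=\vartheta(b_j^2/\eta^2)\,\vartheta(|\nabla\zeta_j|^2/\eta^2),\\
A_j=\ba+\lambda_j(Q_jG_j^{-1}-\ba),\qquad\beta_j=\frac{b_j}{\sqrt{1+b_j^2}}+1-\lambda_j .
\end{gather*}
By Lemma~\ref{Lb}, with constants independent of $\eta$,
\begin{equation}\label{P1}
|A_j-\ba|+2^j|\nabla A_j|+4^j|\nabla^2A_j|\lesssim\eta,\qquad\beta_j+2^j|\nabla\beta_j|+2^j|\nabla\lambda_j|\lesssim1 .
\end{equation}
We also have
\begin{equation}\label{P2}
|A_j-A_{j+1}|+2^j|\nabla A_j|+2^j|\nabla\beta_j|\lesssim_\eta b_j\wedge1\lesssim\beta_j .
\end{equation}
Where $b_j\ge\eta/2$, this follows from~\eqref{P1}. Where $b_j<\eta/2$, the first factors of $\lambda_j$ and $\lambda_{j+1}$ equal $1$, and it follows from Lemma~\ref{Lb}(ii) and (iii).

Let $(\varrho_j)_{j\ge j_0}$ be a smooth dyadic partition of unity in the variable $\ell$, with $\varrho_j$ supported in $\{2^{j-1}\le\ell\le2^{j+1}\}$. Let $\tilde\varrho_j$ be a smooth cutoff in $\ell$, equal to $1$ on $\{2^{j-2}\le\ell\le2^{j+2}\}$ and supported in $\{2^{j-3}\le\ell\le2^{j+3}\}$. From now on we work with the random pair
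\begin{equation}\label{pair}
A=\sum_{j\ge j_0}\varrho_jA_j,\qquad W=\ell^{-2}\sum_{j\ge j_0}\tilde\varrho_j\beta_j^2 .
\end{equation}
It is admissible by~\eqref{P1}. We write $u$ and $\pi=\pi_\omega$ for its densities, and put
\[
q=\int Wu\le1 .
\]
Thus the diffusion is killed by $W$ at a rate given by the squared local error, and $q$ is the probability that this happens. This killing bounds the total expected squared error by one, before we know anything about where the diffusion goes.

\subsection{The environment at the endpoint of the diffusion}

Given $\omega$, let $Y$ have density $\pi_\omega$. Let $Z$ be independent, with density $\chi_{m_0}$.

\begin{prop}\label{Pent}
The relative entropy of the law of $\theta_{Y+Z}\omega$ with respect to $\IP$ is at most $C_\eta$, uniformly in $K$ and $r_0$. Consequently, for every event $\mathcal B$, the probability that $\theta_{Y+Z}\omega\in\mathcal B$ is at most $C_\eta/\log(1/\IP[\mathcal B])$.
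\end{prop}

\begin{proof}
For $m\ge m_0$, let $\Gamma_m=\chi_m*\dots*\chi_{m_0}$. This kernel is $2^m$-regular, because $\chi_m$ is.

\emph{Step 1: shifting the environment.} For $|v|\le2^m$, consider the admissible pair
\[
A^{m,v}(x)=\sum_{j\ge j_0}\varrho_j(x)A_{j\vee m}(x+v),\qquad W^{m,v}(x)=\ell(x)^{-2}\sum_{j\ge m}\tilde\varrho_j(x)\beta_j(x+v)^2 .
\]
Let $\pi^{m,v}_\omega$ be its endpoint density. Note that $\pi^{m,v}_\omega=\pi^{m,0}_{\theta_v\omega}$.

By~\eqref{P2} and Lemma~\ref{Lb}(ii), for $j\ge m$,
\[
|A_j(x)-A_j(x+v)|+|\beta_j(x)-\beta_j(x+v)|\lesssim_\eta2^{m-j}\beta_j(x).
\]
For $j<m$,
\[
|A_j(x)-A_m(x+v)|\lesssim_\eta\sum_{l=j}^m(b_l(x)\wedge1)\lesssim2^{s(m-j)}\beta_j(x).
\]
So the discrepancy $\Delta$ between $(A,W)$ and $(A^{m,v},W^{m,v})$ satisfies
\[
\Delta^2w_{2^m}\lesssim_\eta W\,\Psi(\ell/2^m),\qquad\text{where }\Psi(t)=\min\{t^{\alpha/2},t^{\alpha-2}\}.
\]
Apply Lemma~\ref{Lstab} once with shift $v$ in the environment $\omega$, and once with shift $0$ in the environment $\theta_v\omega$. The triangle inequality and stationarity give
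\begin{equation}\label{shift}
\IE\,\Hel^2(\Gamma_m*\pi_\omega,\Gamma_m*\pi_{\theta_v\omega})\le\eps_m^2:=C_\eta\,\IE\int Wu\,\Psi(\ell/2^m).
\end{equation}
Since $\sum_m\Psi(\ell/2^m)\lesssim1$ and $q\le1$, we have $\sum_m\eps_m^2\le C_\eta$.

\emph{Step 2: summing the entropy over scales.} Define
\[
\rho_m(\omega)=\int(\Gamma_m*\pi_{\theta_{-x}\omega})(x)\,dx .
\]
By stationarity, $\rho_{m_0}$ is the density of $\theta_{Y+Z}\omega$ with respect to $\IP$. Each $\rho_m$ is the $\Gamma_m$-average of the shifts of the bounded probability density $\int\pi_{\theta_{-x}\omega}(x)\,dx$. By the mean ergodic theorem, $\rho_m\to1$ in $L^2(\IP)$. Hence $\Ent(\rho_m):=\IE[\rho_m\log\rho_m]\to0$. Since $|\nabla\log\chi_m|\le2^{-m}$, we also have
\begin{equation}\label{loglip}
|\log\rho_m\circ\theta_v-\log\rho_m|\le2^{-m}|v| .
\end{equation}

The Cauchy--Schwarz inequality gives $(\sqrt{\int F}-\sqrt{\int F'})^2\le\int(\sqrt F-\sqrt{F'})^2$ for nonnegative $F,F'$. Using this, stationarity and~\eqref{shift}, we get
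\[
\IE\big(\sqrt{\rho_m\circ\theta_v}-\sqrt{\rho_m}\big)^2\le\eps_m^2\qquad\text{for }|v|\le2^m .
\]
By the triangle inequality, the same holds for all $v$ with the bound $(1+2^{-m}|v|)^2\eps_m^2$. Now use~\eqref{loglip} and the elementary inequality
\[
x\log(x/y)-x+y\lesssim(1+|\log(x/y)|)(\sqrt x-\sqrt y)^2 .
\]
We obtain $\KL(\rho_m\circ\theta_v\|\rho_m)\lesssim(1+2^{-m}|v|)^3\eps_m^2$. Finally, $\rho_{m+1}=\int\chi_{m+1}(v)\,\rho_m\circ\theta_v\,dv$, so
\begin{align*}
\Ent(\rho_m)-\Ent(\rho_{m+1})&=\int\chi_{m+1}(v)\,\KL(\rho_m\circ\theta_v\|\rho_m)\,dv-\KL(\rho_{m+1}\|\rho_m)\\
&\lesssim\eps_m^2 .
\end{align*}
Summing over $m\ge m_0$ proves the entropy bound. The last claim follows from~\eqref{entineq}.
\end{proof}

We can now show that the killing by $W$ is rare.

\begin{prop}\label{Pq}
For fixed $\eta$, we have $\IE q\to0$ as $r_0\to\infty$, uniformly over $\Lambda$-perfect sets with $R\ge100r_0$.
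\end{prop}

\begin{proof}
Fix $\delta\in(0,\eta]$, and put $S(x)=\sum_{j\ge j_0}b_j(x)^2$. Call $x$ \emph{good} if $S(x)\le\delta^2$ and $|\nabla\zeta_j(x)|\le\eta$ for all $j\ge j_0$. Otherwise call it \emph{bad}. For a large constant $C_1$, let
\[
\mathcal B=\{S(0)>\delta^2/C_1\}\cup\Big\{\sup_{j\ge j_0}|\nabla\zeta_j(0)|>\eta/2\Big\}.
\]
By Lemma~\ref{Lb}, $\IP[\mathcal B]\to0$ as $r_0\to\infty$. By parts (ii) and (iii) of that lemma, if $x$ is bad and $|z|\le2^{m_0}$, then $\theta_{x+z}\omega\in\mathcal B$. Since $|Z|\le2^{m_0}$ with probability at least $c$, Proposition~\ref{Pent} gives
\[
\IE\int_{\rm bad}Wu\le\IE\int_{\rm bad}\pi\le\frac{C_\eta}{\log(1/\IP[\mathcal B])}\longrightarrow0 .
\]

At a good point all the $\lambda_j$ with $j\ge j_0$ equal $1$, so $\beta_j\le b_j$. Tile the plane by squares of side $2^j$. Let $\mathcal Q_j$ be the family of those that contain a good point, and choose such a point $x_Q$ in each. By Lemma~\ref{Locc}(ii),
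\[
\int_{\rm good}Wu\lesssim\sum_{j\ge j_0}\sum_{Q\in\mathcal Q_j}b_j(x_Q)^2\,\pi\big(B(x_Q,C2^j)\big).
\]
Fix $y$, and consider the terms whose ball contains $y$. There are $O(1)$ of them for each $j$. Let $x^*$ be the chosen point in such a term with the smallest $j$. Every other such term has $|x_Q-x^*|\lesssim2^j$, and hence $b_j(x_Q)\lesssim b_j(x^*)$. So the coefficients of these terms add up to at most $CS(x^*)\le C\delta^2$. Integrating in $y$ against $\pi$ gives $\int_{\rm good}Wu\lesssim\delta^2$. Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Comparison with the random walk}

The next estimate holds separately in each environment. Its proof is a two-scale expansion with the flux corrector, as in~\cite{GNO}, except that $\zeta$ is recentered at the local scale $\ell$.

\begin{prop}\label{Ptv}
Almost surely, $\sum_{x\in\IL}|\pi^{\rm rw}(x)-\hat\pi(x)|\lesssim\sqrt q$.
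\end{prop}

\begin{proof}
Put $p_j=\varrho_j\lambda_jG_j^{-1}\nabla u$. By~\eqref{harn}, \eqref{P1} and Lemma~\ref{Lb}(iii), we have $|p_j|+\ell|\nabla p_j|\lesssim u/\ell$. On $\IL$ define
\[
\tilde u=u+\sum_j(\varphi-\varphi_j)\cdot p_j,\qquad\tilde\sigma=\sum_j(\sigma-\sigma_j)\cdot p_j .
\]

\emph{Step 1: $\tilde u\asymp u$.} Suppose that $\lambda_j(x)>0$. Then $b_j$ and $|\nabla\zeta_j|$ are $O(\eta)$ on $B(x,2^{j+2})$. By Lemma~\ref{Lb}(iv), the harmonic function $y_k+\varphi^k(y)$ is within $C2^j$ of a constant in root mean square on this ball. So it satisfies the H\"older estimate, and hence so does $\varphi-\varphi_j$. Averaging over $B(x,t2^j)$, for $0<t\le1$, gives
\[
|\varphi-\varphi_j|(x)\lesssim2^j(t^{a_0}+\eta/t).
\]
Take $t=\sqrt\eta$. If $\eta_0$ is small, it follows that $u/2\le\tilde u\le2u$.

\emph{Step 2: the flux.} Let $\mathcal J_i(x)$ be the flux of $A\nabla u$ from the cell of $x$ to the cell of $x+e_i$. Integrating~\eqref{equ} over a cell gives
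\[
-\sum_iD_i^*\mathcal J_i=\hat f-\hat\pi .
\]
Put $\bar\lambda=\sum_j\varrho_j\lambda_j$ and
\[
\Upsilon(x)=\frac1{\ell(x)}+1-\bar\lambda(x)+{\sum_j}'\,2^{-j}\sum_{y\in\IL,\,|y-x|\le1}|\zeta-\zeta_j|(y).
\]
Here the prime restricts the sum to those $j$ for which $\varrho_j\lambda_j$ does not vanish identically on $B(x,1)$.

We apply the product rule $D_i(FF')=(D_iF)F'+F(\cdot+e_i)D_iF'$, and its analogue for $D_i^*$, with $F'=p_j$. We replace differences of the smooth functions $u$ and $\zeta_j$ by derivatives. Note that $\sum_jG_jp_j=\bar\lambda\nabla u$ and $\sum_jQ_jp_j=(A-(1-\bar\lambda)\ba)\nabla u$. Up to errors of size $O(u\Upsilon/\ell)$, we obtain
\begin{align*}
\omega_iD_i\tilde u&\approx\omega_i\partial_iu+\sum_{j,k}\big(J_i^k-\omega_i(G_j)_{ik}\big)p_j^k\approx\sum_{j,k}J_i^kp_j^k,\\
(\curl\tilde\sigma)_i&\approx\sum_{j,k}\big(J_i^k-(Q_j)_{ik}\big)p_j^k\approx\sum_{j,k}J_i^kp_j^k-\mathcal J_i .
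\end{align*}
Thus
\[
\mathcal J_i=\omega_iD_i\tilde u-(\curl\tilde\sigma)_i+\mathsf e_i,\qquad|\mathsf e|\lesssim u\Upsilon/\ell .
\]
A curl has zero divergence. Summation by parts therefore gives, for every bounded $H$ on $\IL$,
\begin{equation}\label{ident}
\sum H(\hat f-\hat\pi)=-\sum\tilde u\,\LL H+\sum\mathsf e\cdot DH .
\end{equation}

\emph{Step 3: the errors.} We claim that
\begin{equation}\label{err}
\sum_{x\in\IL}u\,\ell^{-2}\,\Upsilon^2\lesssim q .
\end{equation}
The first two parts of $\Upsilon$ are bounded by $C\ell\sqrt W$ throughout the cell of $x$. This follows from $\beta_j\gtrsim2^{-j}$, $\beta_j\ge1-\lambda_j$ and~\eqref{P1}. For the third part, cover the support of $\varrho_j\lambda_j$ by balls of radius $c2^j$, centered in that support, with bounded overlap. On each ball $u$ is constant up to a bounded factor, $\tilde\varrho_j=1$, and $b_j\lesssim\beta_j$. Lemma~\ref{Lb}(iv) then proves~\eqref{err}.

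Next, $|\tilde u-u|\lesssim u\Upsilon$. The sum of $u\ell^{-2}$ over the cells that meet the support of $V$ is $O(1)$, by Lemma~\ref{Locc}(ii). With~\eqref{err} and the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{pot}
\sum|\hat\pi-V\tilde u|\lesssim q+\sqrt q\lesssim\sqrt q .
\end{equation}

\emph{Step 4: conclusion.} Let $F:\IL\to[0,1]$, and let $h(x)$ be the expected value of $F$ at the killing point of the walk started at $x$. Then $0\le h\le1$ and $\LL h=V(h-F)$. Put $\mathcal E=\sum u|Dh|^2$, which is finite. We have
\[
\LL(h^2)(x)=2h\,\LL h(x)+\sum_{y\sim x}\omega_{x,y}(h(y)-h(x))^2 .
\]
Use~\eqref{ident} with $H=h^2$, together with Step 1, \eqref{err} and~\eqref{pot}. This gives $\mathcal E\lesssim1+\sqrt{q\mathcal E}$, so $\mathcal E\lesssim1$. Now take $H=h$ in~\eqref{ident}. Since $\sum h\hat f=\sum F\pi^{\rm rw}$,
\[
\sum F(\pi^{\rm rw}-\hat\pi)=\sum(h-F)(\hat\pi-V\tilde u)+\sum\mathsf e\cdot Dh=O(\sqrt q).\qedhere
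\]
\end{proof}

Combining Proposition~\ref{Ptv} with Lemma~\ref{Lsoft}, we obtain the estimate from which both theorems follow. Almost surely, for all $B\subset K'$ and $1\le M\le R/r_0$,
\begin{equation}\label{main}
\hm_K(B)\lesssim\int_{N\cap B^{[2Mr_0]}}Vu+\sqrt q+M^{-c}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T2}]
Take $\eta=\eta_0$. By Proposition~\ref{Pq}, we can fix $r_0$ and $M\ge100$ so that the last two terms of~\eqref{main} contribute at most $\eps/2$ in expectation, whenever $R\ge Mr_0$.

Let $B$ be the set of points of $K'$ from which the environment is seen to belong to $\mathcal B$. Let $\mathcal B^*$ be the event that some lattice point within distance $2Mr_0+2^{m_0}$ of the origin has this property. Then $\IP[\mathcal B^*]\lesssim(Mr_0)^2\delta$. If $Y\in B^{[2Mr_0]}$ and $|Z|\le2^{m_0}$, then $\theta_{Y+Z}\omega\in\mathcal B^*$. By Proposition~\ref{Pent}, the first term of~\eqref{main} contributes at most $C/\log(1/\IP[\mathcal B^*])$ in expectation. This is at most $\eps/2$ for small $\delta$.

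If $R<Mr_0$, the expectation in the theorem is at most $|K|\delta\lesssim(Mr_0)^2\delta$, which is again small.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S4}

In view of~\eqref{main}, it remains to study the diffusion. We first prove the two dimension bounds for Brownian motion, with polynomially small errors. We then show that such errors survive a small change of coefficients.

\subsection{Brownian motion}

Let $u_0$ and $\pi_0=Vu_0$ correspond to the pair $(\ba,0)$. The next lemma rests on the classical study of $\log|\nabla g|$, where $g$ is the Green function; see~\cite{Car,Mak,JW} and the book~\cite{GaM}. We give a proof because we need a version at a fixed scale.

\begin{lm}\label{Lbm}
For each $\gamma\in(0,1)$ there is $c_\gamma>0$, not depending on $r_0$, such that the following holds for $R$ large, depending on $r_0$ and $\gamma$.
\begin{itemize}
\item[(i)] There is a union $E$ of at most $R^{1+\gamma}$ unit discs with $\pi_0(N\setminus E)\le R^{-c_\gamma}$.
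\item[(ii)] If $K$ is connected, then $\pi_0(N\cap E)\le R^{-c_\gamma}$ for every union $E$ of at most $R^{1-\gamma}$ unit discs.
\end{itemize}
\end{lm}

\begin{proof}
We use linear coordinates in which $L_{\ba}$ is the Laplacian. This changes distances by bounded factors. Let $\Omega$ be the unbounded component of the complement of $\widehat K$, and $g$ its Green function with pole at infinity. Put $\mathsf d=\dist(\cdot,\widehat K)$. By the capacity bound of Lemma~\ref{Lhit}, $g\lesssim1$ on $\{\mathsf d\lesssim R\}$ and $g\asymp1$ on the support of $f$.

Choose $r_1\asymp r_0$ with $N\subset\{\mathsf d<r_1\}$, and let $T$ be the hitting time of $\{\mathsf d\le r_1\}$. The process can be killed in $N$ only if $T<\life$. Before $T$ we have $\ell\lesssim\mathsf d$. By Lemma~\ref{Locc}(i),
\begin{equation}\label{clock}
I:=\int_0^{T\wedge\life}\mathsf d^{-2}(\Xi_t)\,dt\le C\log R
\end{equation}
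except with probability $C/R$. Put $\gamma'=\gamma/4$. By~\eqref{escape}, on $\{T<\life\}$ the killing point is within distance $R^{\gamma'}$ of $\Xi_T$, except with probability $C_{r_0}R^{-2\alpha\gamma'}$.

Let $\mathcal Z$ be a maximal $(r_1/4)$-separated subset of $\Omega\cap\{\mathsf d=r_1\}$. Consider Brownian motion started from $f$ and killed only on $\widehat K$. By the Harnack inequality on a circle of radius of order $R$, its occupation density near $z\in\mathcal Z$ is comparable to $g(z)$. By Lemma~\ref{Lhit}, it spends expected time $O(r_1^2)$ in $\{\mathsf d\le2r_1\}$. After entering $B(z,r_1/4)$, it spends expected time at least $cr_1^2$ in $B(z,r_1/2)$. Therefore
\begin{equation}\label{count}
\sum_{z\in\mathcal Z}g(z)\lesssim1,\qquad P\big[T<\life,\ \Xi_T\in B(z,r_1/4)\big]\lesssim g(z).
\end{equation}

\emph{Proof of (i).} For $a\in(0,1)$, let
\[
h=\max\{\log|\nabla g|,\ \log(ag/\mathsf d)\}\qquad\text{on }\Omega .
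\]
The interior derivative estimates for $g$ give $e^h\asymp_ag/\mathsf d$ and $|\nabla h|\lesssim_a1/\mathsf d$.

The functions $\log|\nabla g|$ and $-\log\mathsf d=\sup_{z\in\widehat K}(-\log|\cdot-z|)$ are subharmonic, and the Laplacian of $\log g$ is $-|\nabla g|^2/g^2$. So on the open set $\{|\nabla g|<2ag/\mathsf d\}$, both entries of the maximum have distributional Laplacian at least $-4a^2\mathsf d^{-2}$, and hence so does $h$. On the open set $\{|\nabla g|>ag/\mathsf d\}$, the function $h$ is harmonic. These two sets cover $\Omega$.

Mollify $h$ at scale $r_1/10$ and apply It\^o's formula. We get
\[
h(\Xi_{T\wedge\life})\ge h(\Xi_0)+\mathcal M_{T\wedge\life}-Ca^2I-C_a,
\]
where $\mathcal M$ is a continuous local martingale with $\langle\mathcal M\rangle_{T\wedge\life}\le C_aI$. Choose $a=a(\gamma)$ so that $Ca^2I\le\frac12\gamma'\log R$ on the event~\eqref{clock}. On that event, the exponential martingale inequality gives $\mathcal M_{T\wedge\life}\ge-\frac12\gamma'\log R$, except with probability $R^{-c(\gamma)}$.

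Since $h(\Xi_0)=-\log R+O_a(1)$, we conclude that $g(\Xi_T)\gtrsim_\gamma R^{-1-\gamma'}$ on $\{T<\life\}$, except with polynomially small probability. By~\eqref{count}, only $O_\gamma(R^{1+\gamma'})$ points $z\in\mathcal Z$ have $g(z)\gtrsim_\gamma R^{-1-\gamma'}$. Their $2R^{\gamma'}$-neighborhood is covered by $O_\gamma(R^{1+3\gamma'})$ unit discs. This proves (i).

\emph{Proof of (ii).} Now $\widehat K$ is a continuum, so $g=\log|\Phi|$ for a conformal map $\Phi$ of $\Omega$ onto the exterior of the unit disc. The function $h=\log|\nabla g|$ is harmonic. Koebe's theorems, applied to local branches of $\log\Phi$ and their inverses, give $|\nabla h|\lesssim1/\mathsf d$ on $\Omega$, and $|\nabla g|\asymp g/\mathsf d$ wherever $g\lesssim1$.

The same martingale argument shows that $g(\Xi_T)\lesssim_{r_0}R^{-1+\gamma'}$ on $\{T<\life\}$, except with probability $CR^{-c(\gamma)}$. There are $O(R^{1-\gamma+2\gamma'})$ points of $\mathcal Z$ within distance $2R^{\gamma'}$ of $E$. By~\eqref{count}, those with $g(z)\lesssim_{r_0}R^{-1+\gamma'}$ contribute at most $C_{r_0}R^{-\gamma+3\gamma'}=C_{r_0}R^{-\gamma/4}$. This proves (ii).
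\end{proof}

\subsection{Change of coefficients}

\begin{lm}\label{Ltrans}
For every admissible pair and every Borel set $E$ with $\pi_0(E)<1$,
\[
\int_EVu\le\frac{C\eta^2\log R+\log2}{\log(1/\pi_0(E))}.
\]
\end{lm}

\begin{proof}
Let $u_1$ correspond to the pair $(\ba,W)$, so that $u_1\le u_0$. Put $t=u/u_1$. Test the equation for $u$ with $\log t$, test the equation for $u_1$ with $t$, and subtract. Since $\int(V+W)u=1$,
\[
\int\big((A-\ba)\nabla u+u\,\ba\nabla\log t\big)\cdot\nabla\log t+\int(V+W)u\log t=\int f\,(1+\log t-t)\le0 .
\]
By ellipticity, \eqref{harn} and Lemma~\ref{Locc}(i),
\[
\int(V+W)u\log t\lesssim\int|A-\ba|^2\frac{|\nabla u|^2}u\lesssim\eta^2\log R .
\]
The left side is the relative entropy between the laws, for the two diffusions, of the killing point together with the cause of the killing ($V$ or $W$). Apply~\eqref{entineq} to the event of being killed by $V$ in $E$. For the second diffusion this event has probability $\int_EVu_1\le\pi_0(E)$.
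\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
We may assume $\eps<1$. Put $\gamma=\eps/2$, fix $\eta$, $r_0$ and $M$, and let $R$ be large.

For (i), take $E$ from Lemma~\ref{Lbm}(i). Let $B$ be the set of points of $K'$ at distance more than $2Mr_0$ from $E$. Then $N\cap B^{[2Mr_0]}\subset N\setminus E$. The set $K'\setminus B$ has at most $C(Mr_0)^2R^{1+\gamma}$ points, so
\[
\hm_K\{y:\hm_K(y)<R^{-1-\eps}\}\le\hm_K(B)+C(Mr_0)^2R^{-\eps/2}.
\]

For (ii), let $B=\{y:\hm_K(y)>R^{-1+\eps}\}$. This set has at most $R^{1-\eps}$ points, so $B^{[2Mr_0]}$ is covered by $R^{1-\gamma}$ unit discs. It depends on $\omega$, but Lemma~\ref{Lbm}(ii) holds for all such unions at once.

In both cases $\pi_0(N\cap B^{[2Mr_0]})\le R^{-c_\gamma}$. By~\eqref{main} and Lemma~\ref{Ltrans},
\[
\limsup_{R\to\infty}\,\sup_K\,\IE\hm_K(B)\lesssim\frac{\eta^2}{c_\gamma}+\sup_K\sqrt{\IE q}+M^{-c}.
\]
Let $M\to\infty$, then $r_0\to\infty$ using Proposition~\ref{Pq}, and finally $\eta\to0$. This proves (i) and (ii).

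For connected $K$, let $y$ be sampled from $\hm_K$. By (i) and (ii), the variable $-\log\hm_K(y)/\log R$ tends to $1$ in probability, uniformly in $K$. Since $|K|\lesssim R^2$, it exceeds $t$ with probability at most $CR^{2-t}$, so it is uniformly integrable. This gives~\eqref{entropy}.
\end{proof}

\end{document}
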